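\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[equation]{Remark}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Not}[equation]{Notation}
\newtheorem{Conv}[equation]{Convention}
\newtheorem{Cons}[equation]{Construction}
\newtheorem{Hyp}[equation]{Hypotheses}
\newtheorem{Rec}[equation]{Recollection}
\newcommand{\nc}{\newcommand}
\nc{\dmo}{\DeclareMathOperator}
\dmo{\Hom}{Hom}\dmo{\End}{End}\dmo{\Ind}{Ind}\dmo{\Res}{Res}\dmo{\Irr}{Irr}
\dmo{\Aut}{Aut}\dmo{\Out}{Out}\dmo{\br}{br}\dmo{\tr}{tr}\dmo{\Ext}{Ext}
\dmo{\GL}{GL}\dmo{\GU}{GU}\dmo{\PGL}{PGL}\dmo{\PSL}{PSL}\dmo{\RHom}{RHom}
\nc{\kk}{\Bbbk}\nc{\OO}{\mathcal O}\nc{\bbM}{\mathbb M}\nc{\bbZ}{\mathbb Z}
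\nc{\bbF}{\mathbb F}\nc{\bbQ}{\mathbb Q}\nc{\bbN}{\mathbb N}
\nc{\bG}{\mathbf G}\nc{\bL}{\mathbf L}\nc{\bU}{\mathbf U}\nc{\bT}{\mathbf T}
\nc{\bB}{\mathbf B}\nc{\bH}{\mathbf H}\nc{\bK}{\mathbf K}\nc{\bM}{\mathbf M}
\nc{\bA}{\mathbf A}
\nc{\RG}{\mathrm R\Gamma}\nc{\RGc}{\mathrm R\Gamma_{\!c}}\nc{\GGc}{\mathrm G\Gamma_{\!c}}
\nc{\inv}{^{-1}}\nc{\eps}{\varepsilon}
\nc{\tristars}{\begin{center}$*\;*\;*$\end{center}}

\begin{document}

\title{Finiteness of sources of simple modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\normalsize
We prove Feit's conjecture: a finite $p$-group has only finitely many representations that occur as sources of simple modules with that vertex, in any finite group. We also answer a question of Puig in the negative, by showing that the vertex of a simple module does not bound the defect of its block at any odd prime. The proof therefore has to control blocks of unbounded defect, which we do by means of permutation complexes coming from geometry.
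\end{abstract}

\maketitle
\tableofcontents

%------------------------------------------------------------------------------
\section{Introduction}

Let $\kk$ be an algebraically closed field of characteristic $p>0$. Green \cite{Gre59} attaches two local invariants to an indecomposable $\kk$-linear representation $M$ of a finite group $G$. A \emph{vertex} of $M$ is a minimal subgroup $Q$ such that $M$ is a summand of a module induced from $Q$; it is a $p$-group. A \emph{source} is an indecomposable $\kk Q$-module $V$ such that $M$ is a summand of $\Ind_Q^GV$. These are the invariants preserved by the Green correspondence \cite{Gre64}.

Balmer and Dell'Ambrogio \cite{BD21} showed that vertices, sources and the Green correspondence exist for every Krull-Schmidt Mackey 2-functor. A theory of such generality cannot predict \emph{which} sources occur. Any indecomposable $\kk Q$-module with vertex $Q$ is its own source, and there are infinitely many of those unless $Q$ is cyclic. At the 1979 Santa Cruz conference, Feit \cite{Fei80} conjectured that simple modules behave very differently. We prove his conjecture.

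\begin{Thm}[Theorem~\ref{Thm:Feit}]\label{Thm:intro-Feit}
Let $Q$ be a finite $p$-group. Up to isomorphism, only finitely many $\kk Q$-modules occur as sources of simple $\kk G$-modules with vertex $Q$, as $G$ runs through all finite groups containing $Q$.
\end{Thm}

Since a simple module $S$ is a summand of $\Ind_Q^GV$, Shapiro's lemma gives for instance:

\begin{Cor}
For a simple module $S$ over a finite group $G$, the dimension of $H^n(G,S)$ is bounded in terms of $n$ and the order of a vertex of $S$.
\end{Cor}

\tristars

The expected route to Theorem~\ref{Thm:intro-Feit} had two steps; see \cite{DM12}. One is Puig's conjecture that there are finitely many source algebras with a given defect group. The other is a question of Puig, studied in \cite{Zha94}: for odd $p$, is the defect of a block bounded in terms of the vertex of any one of its simple modules? For $p=2$ the groups $\PSL_2(q)$ have long been known to be an exception \cite{Erd77}. It turns out that every prime has such an exception.

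\begin{Thm}[Theorem~\ref{Thm:example}]\label{Thm:intro-example}
Let $p$ be odd, and let $q$ be a prime power such that the $p$-part of $q-1$ is $p^a>1$. The principal $p$-block of $\PSL_p(q)$, whose defect groups have order $p^{a(p-1)}$, contains a simple module with vertex $C_p\times C_p$.
\end{Thm}

So Feit's conjecture cannot be reduced to blocks of bounded defect in this way, and we need estimates that are uniform in the defect. Let $Q$ act on a finite group $G$, and let $\bbM$ be the sum of all indecomposable $p$-permutation $\kk[G\rtimes Q]$-modules which are projective over $G$. For a $Q$-stable simple module $S$, the number $\delta_Q(S)=\dim\Hom_G(\bbM,S)$ bounds the indecomposable summands of $S$ as a $\kk Q$-module. Our main tool is:

\begin{Thm}[Theorem~\ref{Thm:bounded-rank}]
Let $G$ be a finite reductive group in characteristic different from $p$, on which $Q$ acts by algebraic automorphisms. For $S$ simple, $\delta_Q(S)$ is bounded in terms of $|Q|$ and the rank of $G$.
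\end{Thm}

When $Q$ does not lie in a torus, as in Theorem~\ref{Thm:intro-example}, the usual Deligne-Lusztig varieties do not detect it. We use larger varieties, the extreme case being the algebraic group itself. They have bounded dimension and controllable fixed points, and this suffices to bound their permutation complexes term by term.

Clifford theory writes a primitive simple module as a tensor product, with one factor for each chief factor of the group. Nearly all factors have defect zero, and we show that these contribute torsion elements of the Dade group. For the remaining factors of Lie type, we pass to bounded rank by an equivariant Jordan decomposition and by Harish-Chandra restriction.

\begin{Rem}
The proof of Theorem~\ref{Thm:intro-Feit} uses the classification of finite simple groups. The conjecture was known for cyclic vertices, for $p$-solvable groups by work of Puig (cf.~\cite{Pui90}), and for symmetric groups and their relatives by Danz and M\"uller \cite{DM12}. The latter paper also gives a reduction to quasi-simple groups that is conditional on the two steps above. Donovan's conjecture has recently been proved in \cite{OAI26}. It concerns Morita classes of blocks of bounded defect, and we do not use it.
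\end{Rem}

\begin{Rem}
Several ideas below have a history. Proposition~\ref{Prop:DL} refines an argument of Bonnaf\'e and Rouquier \cite[\S8]{BR03}. That argument was used to bound decomposition numbers by Dudas \cite{Dud13}, and Eteve's tilting representations \cite{Ete24} are closely related. Section~\ref{sec:Jordan} rests on \cite{BDR17}; equivariant versions of that work are due to Ruhstorfer \cite{Ruh22}. The abacus moves of Section~\ref{sec:classical} are those of Scopes \cite{Sco91}, which Hiss and Kessar \cite{HK00,HK05} carried over to classical groups. The transfer argument in Section~\ref{sec:example} is a special case of Benson's description of the image of the transfer \cite{Ben93}.
\end{Rem}

Sections~\ref{sec:prelim} and~\ref{sec:delta} concern arbitrary finite groups, Sections~\ref{sec:bounded}--\ref{sec:classical} mostly groups of Lie type, and Section~\ref{sec:Feit} assembles the proof. Section~\ref{sec:example} can be read independently.

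%------------------------------------------------------------------------------
\section{Modular preliminaries}\label{sec:prelim}

Simple modules and their sources are defined over $\overline{\bbF}_p$, so we take $\kk=\overline{\bbF}_p$. Modules are finite-dimensional. We write $\sigma Y$ for the Frobenius twist of a module $Y$, and $\OO$ for a large enough complete discrete valuation ring of characteristic zero with residue field $\kk$.

\begin{Conv}
Throughout, $Q$ is a finite $p$-group. A number is \emph{bounded} if it has a bound depending only on $p$, on $|Q|$ and on the bounds assumed in the statement at hand.
\end{Conv}

\begin{Not}\label{Not:extension}
Let $Q$ act on a finite group $N$, not necessarily faithfully, and let $T$ be a $Q$-stable simple $\kk N$-module. As $H^1(Q,\kk^\times)=H^2(Q,\kk^\times)=0$, the action of $Q$ on $\End_\kk(T)$ comes from a unique $\kk Q$-module structure on $T$, which we denote $T|_Q$. Thus $T$ extends uniquely to $N\rtimes Q$. If $Q$ acts through a homomorphism to $N$, then $T|_Q$ is the usual restriction.
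\end{Not}

\begin{Rec}\label{Rec:Dade}
A $\kk Q$-module $W$ is \emph{endo-permutation} if $W\otimes W^*$ is a permutation module. Up to isomorphism it has at most one indecomposable summand with vertex $Q$, its \emph{cap}. If it has a cap then so do its restrictions. The caps form the Dade group $D(Q)$ under tensor product \cite{Dad78}. This group is finitely generated \cite{Pui90} and is finite for cyclic $Q$. The Frobenius twist acts trivially on $\bbQ\otimes D(Q)$, by the description of that space in \cite{BT00}.
\end{Rec}

\begin{Def}
A class of $\kk Q$-modules has \emph{finite type} if its members have, altogether, finitely many isomorphism classes of indecomposable summands. A $\kk Q$-module is \emph{torsion} if the sources of its indecomposable summands are endo-permutation modules of finite order in their Dade groups.
\end{Def}

\begin{Rem}\label{Rem:closure}
We record some elementary facts.
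\begin{enumerate}[(1)]
\item By Green's indecomposability theorem, an indecomposable $\kk Q$-module is induced from its source. So the torsion modules form a class of finite type. Also, when proving for all $Q$ that certain modules $T|_Q$ are torsion or of finite type, it suffices to consider their summands with vertex $Q$.
\item Both notions are preserved by restriction, induction and tensor induction. For the last, expand the tensor induction of a sum of induced modules by the distributive law: each term is induced from a product of at most $|Q|$ tensor-induced restrictions of the given modules.
\item Finite type is preserved by tensor products with boundedly many factors. Being torsion is preserved by tensor products with \emph{any} number of factors.
\end{enumerate}
\end{Rem}

\begin{Rem}\label{Rem:Clifford}
Two formulas follow from the uniqueness in Notation~\ref{Not:extension}.
\begin{enumerate}[(1)]
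\item Let $S$ be a $Q$-stable simple module whose restriction to a $Q$-stable normal subgroup is multiplicity-free. Then $S|_Q\simeq\bigoplus_T\Ind_{Q_T}^Q(T|_{Q_T})$, where $T$ runs through the $Q$-orbits of constituents and $Q_T$ is the stabilizer.
\item Let $Q$ act on $K_1\times\dots\times K_n$ permuting the factors, and let $T=T_1\boxtimes\dots\boxtimes T_n$ be simple and $Q$-stable. Then $T|_Q$ is the tensor product, over the orbits of $Q$ on the factors, of the modules tensor-induced from $T_i|_{N_Q(K_i)}$.
\end{enumerate}
\end{Rem}

A simple module is \emph{primitive} if it is not induced from a proper subgroup. Every simple module is induced from a primitive one, with which it shares a vertex and a source.

\begin{Lem}\label{Lem:tensor}
Let $S$ be a primitive simple $\kk G$-module with vertex $P$, and let $1=G_0<\dots<G_n=G$ be a chief series. There are central extensions $N_i$ of $G_i/G_{i-1}$ by finite $p'$-groups, acted on by $G$, and $G$-stable simple $\kk N_i$-modules $T_i$ such that:
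\begin{enumerate}[\rm(a)]
\item $S|_Q\simeq T_1|_Q\otimes\dots\otimes T_n|_Q$ for every $p$-subgroup $Q\le G$;
\item the vertices of $T_i$ have order at most $[P\cap G_i:P\cap G_{i-1}]$.
\end{enumerate}
\end{Lem}

\begin{proof}
By primitivity $S|_{G_i}$ is homogeneous, so the image $A_i$ of $\kk G_i$ in $\End_\kk(S)$ is a matrix algebra. Let $B_i=\End_\kk(T_i)$ be the centralizer of $A_{i-1}$ in $A_i$. Then $\End_\kk(S)=\bigotimes B_i$ as $G$-algebras, which gives (a). Let $N_i$ be the group of pairs $(g,u)\in G_i/G_{i-1}\times B_i^\times$ such that $\det u=1$ and $u$ induces the same automorphism of $B_i$ as $g$. The elements $u$ span $B_i$ because $G_i$ spans $A_{i-1}\otimes B_i$. So $T_i$ is simple.

The simple summand of $S|_{G_i}$ is $G$-stable, so by the Mackey formula it is projective relative to $P\cap G_i$. By Higman's criterion $1\in A_i$ is a relative trace from $P\cap G_i$, hence from $(P\cap G_i)G_{i-1}$. Since $A_i^{G_{i-1}}=B_i$, this gives (b).
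\end{proof}

If $G_i/G_{i-1}$ is non-abelian, we may view $T_i$ as an outer tensor product of simple modules for quasi-simple groups with centers of $p'$-order, and apply Remark~\ref{Rem:Clifford}\,(2).

\begin{Lem}\label{Lem:rank}
If a block contains a simple module whose vertex has bounded order, then its defect groups have bounded sectional rank.
\end{Lem}

\begin{proof}
By Kn\"orr \cite{Kno79} there are a vertex $P$ and a defect group $D$ with $C_D(P)\le P\le D$. Let $A$ be a maximal abelian normal subgroup of $D$. The fixed points of the $\bbF_pP$-module $\Omega_1(A)$ lie in $P$, so $A$ has rank at most $|P|\log_p|P|$. Finally $D/A$ embeds in $\Aut(A)$, and it is a standard fact that the sectional rank of a $p$-group of automorphisms of $A$ is bounded in terms of the rank of $A$.
\end{proof}

%------------------------------------------------------------------------------
\section{The invariant $\delta$}\label{sec:delta}

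\begin{Rec}\label{Rec:Brauer}
Let $M$ be a $p$-permutation $\kk\Gamma$-module and $X\le\Gamma$ a $p$-subgroup. The Brauer quotient $M(X)$ is a $p$-permutation module for $N_\Gamma(X)/X$, and its formation commutes with tensor products and duals. By \cite{Bro85}, $M\mapsto M(X)$ is a bijection from the indecomposables with vertex $X$ to the indecomposable projectives. If $M$ is any other indecomposable then $M(X)$ has no projective summand, and it vanishes unless $X$ lies in a vertex of $M$.

Call a bounded complex \emph{reduced} if it has no nonzero contractible summand. If $Z$ is a reduced complex of $p$-permutation modules, then $Z(X)$ has no nonzero contractible summand with projective terms. Indeed, a map between indecomposables with vertex $X$ is invertible as soon as its Brauer quotient is.

We also use Bouc's criterion \cite{Bou98}: if all Brauer quotients of a bounded complex of $p$-permutation modules have cohomology only in degree zero, then the complex is homotopy equivalent to a $p$-permutation module.
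\end{Rec}

\begin{Def}
Let $\Gamma=G\rtimes Q$. A subgroup $X\le\Gamma$ is \emph{transversal} if $X\cap G=1$, and is a \emph{complement} if moreover $GX=\Gamma$. Let $\bbM(\Gamma)$ be the direct sum of all indecomposable $p$-permutation $\kk\Gamma$-modules with transversal vertices, one from each isomorphism class. For a $\kk G$-module $Y$ set
\[
\delta_Q(Y)=\dim\Hom_G(\bbM(\Gamma),Y).
\]
Since $\bbM(\Gamma)$ is projective over $G$, this number is additive in $Y$. It therefore makes sense for ordinary characters, by reduction modulo $p$. It is unchanged if $Q$ is replaced by another complement.
\end{Def}

\begin{Prop}\label{Prop:criterion}
Consider a class of $Q$-stable simple modules $S$ such that $\delta_Q(S)$ is bounded and $\sigma^m(S|_Q)\simeq S|_Q$ for a bounded $m\ge1$. Then the modules $S|_Q$ form a class of finite type.
\end{Prop}

\begin{proof}
We have $S|_Q\simeq\Hom_G(\kk[\Gamma/Q],S)$. So each indecomposable summand of $S|_Q$ is a summand of $\Hom_G(\bbM(\Gamma),S)$. These summands therefore have bounded dimension and fall into boundedly many isomorphism classes, which $\sigma^m$ permutes. Each is thus defined over a finite field of bounded order.
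\end{proof}

\begin{Lem}\label{Lem:delta}
\begin{enumerate}[\rm(a)]
\item Let $K\le G$ be normal in $\Gamma$, with $G/K$ abelian of bounded $p$-rank. Then $\delta_Q(Y)$ is at most a bounded multiple of the largest $\delta_X(Y|_K)$, for $X$ transversal.
\item If $Q$ acts on both factors of $G=G_1\times G_2$, then $\delta_Q(Y_1\boxtimes Y_2)\le\delta_Q(Y_1)\,\delta_Q(Y_2)$.
\end{enumerate}
\end{Lem}

\begin{proof}
(a) The groups $H^1(R,G/K)$, for $R\le Q$, have bounded order. So the subgroups $KX$ fall into boundedly many conjugacy classes. Now $\bbM(\Gamma)$ is a summand of the sum, over these classes, of the $\Ind_{KX}^\Gamma\bbM(KX)$. Apply the Mackey formula.

(b) The module $\kk[\Gamma/X]$ is a summand of $\kk[\Gamma/G_2X]\otimes\kk[\Gamma/G_1X]$. Hence $\bbM(\Gamma)$ is a summand of $\bbM(G_1\rtimes Q)\otimes\bbM(G_2\rtimes Q)$.
\end{proof}

The next comparison involves no constant, so it can be iterated any number of times.

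\begin{Prop}\label{Prop:transfer}
Let $L\le G$ be $Q$-stable and let $b\in\OO G$ and $c\in\OO L$ be $Q$-stable block idempotents. Let $f=bfc$ be an idempotent of $\OO G$ fixed by $L\rtimes Q$. Suppose that for some $\psi\in\Irr(c)$ the character $\chi_0=\OO Gf\otimes_{\OO L}\psi$ is irreducible, of height zero, and of the same defect as $\psi$. Then
\[
\delta_Q(\chi)\le\delta_Q(f\chi)\qquad\text{for all }\chi\in\Irr(b),
\]
where $f\chi$ is the character of $L$ on the image of $f$ in a module affording $\chi$.
\end{Prop}

\begin{proof}
Write $\Gamma_L=L\rtimes Q$ and let $D$ be a defect group of $b$. The primitive $\Gamma$-algebra $\OO Gb$ has defect groups of order $|D||Q|$. Those of the $\Gamma_L$-algebra $\OO Lc$ are at least as large, because of $\psi$. Let $z\in Z(\OO Lc)$ be the image of $f$ under the projection $\OO G\to\OO L$. It acts on $\psi$ by the unit $|L|\chi_0(1)/|G|\psi(1)$, so it is invertible. Hence $z$ is not a sum of relative traces from subgroups of $\Gamma_L$ of order less than $|D||Q|$, and neither is $f$. Thus $\br_P(f)\neq0$ for some $P\le\Gamma_L$ which is a defect group of the $\Gamma$-algebra $\OO Gb$. In other words, $f$ contains a source idempotent.

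Let $M$ be an indecomposable summand of $b\bbM(\Gamma)$, with vertex $X$. It is a summand of $\Ind_{GX}^\Gamma(\kk Gj)$, for a primitive idempotent $j\in(\kk Gb)^X$ with $\br_X(j)\ne0$. Maximal local pointed groups on a primitive algebra are conjugate \cite[\S18]{The95}, so we may assume $X\le P$ and $j=jf=fj$. Then $M$ is a summand of $\Ind_{GX}^\Gamma(\kk Gf)\simeq\kk Gf\otimes_{\kk L}\kk[\Gamma_L/X]$. So $b\bbM(\Gamma)$ is a summand of $\kk Gf\otimes_{\kk L}\bbM(\Gamma_L)$, and we conclude by adjunction.
\end{proof}

\begin{Not}
For a bounded complex $Z$ of projective $\kk C$-modules, set
\[
\|Z\|_C=\max_S\sum_i\dim\Hom_C(Z^i,S),\qquad |Z|_C=\max_S\sum_i\dim\Hom_{\mathrm D(\kk C)}(Z,S[i]),
\]
where $S$ runs through the simple modules. The first number measures the terms of $Z$. The second only depends on its homotopy type.
\end{Not}

\begin{Lem}\label{Lem:all-but-one}
Let $C\trianglelefteq N$, with $P=N/C$ a $p$-group of bounded order. Let $Z$ be a complex of $\kk N$-modules, projective over $C$, lying in a bounded range of degrees and with no nonzero contractible summand made of projectives. Write $Z^i=Z^i_0\oplus Z^i_1$, where $Z^i_1$ is projective and $Z^i_0$ has no projective summand. Suppose that $|Z|_C$ is bounded and that $\|Z_0^i\|_C$ is bounded for all $i$ but one. Then $\|Z\|_C$ is bounded.
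\end{Lem}

\begin{proof}
Let $T$ be a simple $\kk N$-module. Its restriction to $C$ is semisimple of length at most $|P|$, and every simple $\kk C$-module occurs in such a restriction. For $Y$ projective over $C$, consider the $\kk P$-module $Y_T=\Hom_C(Y,T)$. We must bound the dimension of the terms of $Z_T$, knowing that its cohomology has bounded dimension.

We have $\widehat H^*(P,Y_T)=\widehat{\Ext}{}^*_N(Y,T)$. If $Y$ is projective then $Y_T$ is free. If $Y$ has no projective summand then no nonzero map $Y\to T$ factors through a projective, so
\[
\dim Y_T\le|P|\dim (Y_T)^P=|P|\dim\widehat H^0(P,Y_T).
\]
In any bounded range of degrees, the Tate cohomology of the complex $Z_T$ is bounded, and so is that of all its terms but one. The same then holds for the remaining term. Hence all the $(Z_0^i)_T$ have bounded dimension.

The socle of $(Z_1^i)_T$ consists of maps $Z^i\to T$ factoring through the projective cover of $T$. They vanish on the image of $Z^{i-1}$, for otherwise $Z$ would have a contractible summand made of projectives. So they are cocycles, and the rank of $(Z_1^i)_T$ is at most $\dim H^*(Z_T)+\dim(Z^{i+1})_T$. Conclude by descending induction on $i$.
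\end{proof}

%------------------------------------------------------------------------------
\section{Reductive groups of bounded rank}\label{sec:bounded}

Let $\bG$ be a connected reductive group in positive characteristic different from $p$, with a Steinberg endomorphism $F$. We write $G=\bG^F$, and similarly for other $F$-stable subgroups. Derived subgroups are denoted $\bG'$, and $G'$ means $(\bG')^F$. Cohomology has coefficients in $\kk$.

\begin{Rec}\label{Rec:algebraic}
An action of $Q$ is \emph{algebraic} if it is by automorphisms of the algebraic group $\bG$ commuting with $F$. Let $X$ be a subgroup of $\bG\rtimes Q$ meeting $\bG$ trivially. Steinberg's results on semisimple automorphisms \cite{Ste68}, applied along a composition series of $X$, give the following. The fixed group $\bG^X$ is reductive and its group of components is a $p$-group. If the rank of $\bG$ is bounded, then the order of this $p$-group is bounded, and so is the number of conjugacy classes of such subgroups $X$. By Lang's theorem, $G\rtimes Q$ then has boundedly many classes of transversal subgroups.
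\end{Rec}

\begin{Rec}\label{Rec:Weil}
Let $K$ be a quasi-simple group of the form $\bK^{F_1}$, with $\bK$ simple and simply connected. Automorphisms of $K$ come from bijective endomorphisms of $\bK$ \cite[\S2.5]{GLS98}. Any action of $Q$ on $K$ becomes algebraic after a restriction of scalars \cite{Dig99}, which replaces $\bK$ by $\bK^m$ for some $m\le|Q|$. For instance, if $F_1=F_0^m$, compose $F_0$ with a cyclic permutation of the factors of $\bK^m$. The fixed group is $K$, and the inverse permutation induces the field automorphism $F_0$.

Embedding the center equivariantly in a torus of bounded dimension gives a \emph{regular embedding}: a group $\bG$ with connected center and an algebraic action of $Q$, such that $G'=K$. Whenever $\bG$ has connected center, simple $\kk G$-modules are multiplicity-free over $G'$ \cite{Gec93}. The simple $\kk G$-modules above a simple $\kk K$-module $T$ form one orbit under the $p'$-group $\Hom(G/K,\kk^\times)$. So if $T$ is $Q$-stable, it lies under a $Q$-stable $S$, and $T|_Q$ is a summand of $S|_Q$.
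\end{Rec}

\begin{Rec}\label{Rec:Rickard}
Let a finite group act on a quasi-projective variety $Y$. By Rickard \cite{Ric94}, $\RGc(Y)$ is represented by a reduced complex $\GGc(Y)$ of $p$-permutation modules in degrees $[0,2\dim Y]$, such that $\GGc(Y)(X)$ is homotopy equivalent to $\GGc(Y^X)$ for every $p$-subgroup $X$. The vertices of its terms fix points of $Y$.
\end{Rec}

\begin{Rec}\label{Rec:depth}
For $w$ in the Weyl group $W$, let $Y(w)\to X(w)$ be the Deligne-Lusztig torsor under $\bT^{wF}$, of dimension $\ell(w)$. The complex $\RGc(Y(w))$ is perfect over $\kk G$. Let $S$ be a simple $\kk G$-module. By \cite[Theorem~A and \S8]{BR03}, there is a $w$ with $\RHom_G(\RGc(Y(w)),S)\neq0$. If $\ell(w)$ is minimal, the projective cover of $S$ occurs in the reduced projective model of $\RGc(Y(w))$ only in degree $\ell(w)$. We call this minimal length the \emph{depth} of $S$. For a disconnected reductive group, the depth of a simple module is the common depth of its constituents over the rational points of the identity component.
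\end{Rec}

\begin{Prop}\label{Prop:DL}
Suppose that the rank of $\bG$ is bounded. Then $|\RGc(Y(w))|_G$ is bounded for all $w\in W$, and the reduction modulo $p$ of every $\chi\in\Irr(G)$ has bounded length.
\end{Prop}

\begin{proof}
We let $w$ be any word in the simple reflections, of length $n$ at most the number of positive roots, with its variety $Y(w)$ as in \cite{BR03}. There are boundedly many such words. Let
\[
h^i_w(S)=\dim\Hom(\RGc(Y(w)),S[-i]),
\]
the multiplicity of the projective cover of $S$ in degree $i$ of the reduced projective model. Let $\mathcal S_n$ be the set of simple modules with $h^*_x(S)\ne0$ for some word $x$ of length at most $n$. Write $d_{\chi S}$ for the decomposition numbers. We show by induction on $n$ that the numbers $h^i_w(S)$ and $\sum_{S\in\mathcal S_n}d_{\chi S}$ are bounded. By Recollection~\ref{Rec:depth} this proves both claims.

Let $\partial$ be the cone of $\RGc(Y(w))\to\RG(Y(w))$. The variety $X(w)$ has a smooth compactification with normal crossings, whose strata are the $X(x)$ for the subwords $x$ of $w$. The covering $Y(w)$ is abelian and tame. By \cite[Th\'eor\`eme~1.2]{BR09}, its normalization restricts over $X(x)$ to $Y(x)/N_x$, for a subgroup $N_x\le\bT^{xF}$. Let $j$ be the inclusion of $X(w)$, and $\mathcal F$ the direct image of the constant sheaf of $Y(w)$. On a stratum of codimension $c$, the sheaf $R^ij_*\mathcal F$ is the $i$-th cohomology of the local monodromy group. It is a sum of $\binom ci$ copies of the direct image of the constant sheaf of $Y(x)/N_x$. So $\partial$ is an iterated extension of boundedly many complexes
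\[
\RGc(Y(x))\otimes^{\mathrm L}_{\kk N_x}\kk\,[-i],\qquad \ell(x)<n,\quad 0\le i\le n.
\]
The abelian group $N_x$ has boundedly many generators, so the minimal projective resolution of its trivial module has bounded rank in each degree. By induction, $\dim\Hom(\partial,S[i])$ is bounded for bounded $i$, and it vanishes if $S\notin\mathcal S_{n-1}$.

The variety $Y(w)$ is smooth and quasi-affine. As observed by Haastert, Artin's vanishing theorem on an affine variety containing it implies that $\RGc(Y(w))\to\RG(Y(w))$ induces zero on $\Hom(-,S[-i])$ for $i\ne n$; see \cite{Haa86} and \cite[\S8]{BR03}. So for $i\neq n$ the number $h^i_w(S)$ is bounded, and it vanishes outside $\mathcal S_{n-1}$. Taking characters, we get
\[
\sum_i(-1)^i\sum_Sh^i_w(S)\,d_{\chi S}=\sum_{\theta\in\Irr(\bT^{wF})}\langle\chi,R_w(\theta)\rangle .
\]
At most $|W|$ terms on the right are nonzero, each of absolute value at most $|W|^{1/2}$. On the left, the terms with $i\ne n$ are bounded by induction. So $\sum_Sh^n_w(S)d_{\chi S}$ is bounded for all $\chi$. Every $S$ occurs in some $\chi$, and the induction step follows.
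\end{proof}

\begin{Not}
Let $\bL\bU$ be a parabolic subgroup of $\bG$, with unipotent radical $\bU$ and $F$-stable Levi complement $\bL$. For an $F$-stable closed normal subgroup $\bH$ of $\bL$, set
\[
Y(\bU,\bH)=\{g\bU\in\bG/\bU\mid g\inv F(g)\in\bU\,\bH\,F(\bU)\}.
\]
The usual Deligne-Lusztig variety is $Y(\bU,1)$.
\end{Not}

\begin{Lem}\label{Lem:varieties}
Suppose that $\bH\supseteq\bL'$, and that the rank of $\bG$ and the order of $\bH/\bH^\circ$ are bounded. Then $|\RGc(Y(\bU,\bH))|_G$ is bounded.
\end{Lem}

\begin{proof}
Choose an $F$-stable Borel subgroup $\bT\bU_1$ of $\bL$, with $\bT$ an $F$-stable maximal torus. Set $\bU_2=\bU\bU_1$ and $\bA=(\bT\cap\bH)^\circ$. Dividing by $\bU_1$ only shifts cohomology. By the Bruhat decomposition of $\bH$, the quotient is stratified by boundedly many $G$-varieties
\[
\{g\bU_2\mid g\inv F(g)\in\bU_2\,\bA\,n\,F(\bU_2)\}\simeq Y_n\times_A\bA,\qquad n\in N_\bH(\bT).
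\]
Here $A=\bA^{nF}$, and $Y_n$ is defined by $g\inv F(g)\in\bU_2nF(\bU_2)$, so it is isomorphic to some $Y(w)$. For $S$ simple,
\[
\RHom_G(\RGc(Y_n\times_A\bA),S)\simeq\RHom_A\big(\RGc(\bA),\RHom_G(\RGc(Y_n),S)\big).
\]
By Proposition~\ref{Prop:DL}, the inner complex is built from boundedly many one-dimensional $\kk A$-modules. Each of them contributes the dual of the cohomology of a Kummer local system on the torus $\bA/A$, which has dimension at most $2^{\dim\bA}$.
\end{proof}

\begin{Cons}\label{Cons:Levi}
Let $Q$ act algebraically. Let $\bT_Q$ be an $F$-stable maximal torus of $(\bG^Q)^\circ$, contained in a Borel subgroup $\bB_Q$ of that group. A generic cocharacter of $\bT_Q$ in the chamber of $\bB_Q$ defines a $Q$-stable parabolic subgroup $\bL_0\bU$ of $\bG$, where $\bL_0=C_\bG(\bT_Q)$ and $\bT_Q\bU^Q=\bB_Q$. We have $(\bL_0^Q)^\circ=\bT_Q$, which is central in $\bL_0$. So $(\bL_0')^Q$ is a finite $p$-group.
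\end{Cons}

\begin{Thm}\label{Thm:bounded-rank}
Let $Q$ act algebraically on $\bG$, and suppose that the rank of $\bG$ is bounded. Then $\delta_Q(S)$ is bounded for simple $\kk G$-modules $S$, and $\delta_Q(\chi)$ is bounded for $\chi\in\Irr(G)$.
\end{Thm}

\begin{proof}
The second claim follows from the first and Proposition~\ref{Prop:DL}. Let $\Gamma=G\rtimes Q$. For $X$ transversal, $C_G(X)$ is normal in $N_\Gamma(X)/X$, and the quotient is a $p$-group of order at most $|Q|$. If $M$ is a $p$-permutation module with transversal vertices, then $M(X)$ is projective over $C_G(X)$. Call $M$ \emph{small} if $\|M(X)\|_{C_G(X)}$ is bounded for all transversal $X$. We prove by induction on $|Q|$ that $\bbM(\Gamma)$ is small. The case $X=1$ then gives the theorem.

\smallskip\emph{Step 1: smaller vertices.} Let $\bbM_{-1}$ be the sum of those summands of $\bbM(\Gamma)$ whose vertices are not complements. It is a summand of the sum of the $\Ind_{G\rtimes R}^\Gamma\bbM(G\rtimes R)$ for $R<Q$. A Brauer quotient of such an induced module is a sum of at most $|Q|$ Brauer quotients of conjugates of $\bbM(G\rtimes R)$. So $\bbM_{-1}$ is small by induction.

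Any other summand $M$ has a complement $X$ as a vertex, and $M(X)$ is the projective cover of a simple $\kk C_G(X)$-module. Let $\bbM_n$ be the sum of those $M$ for which this simple module has depth $n$. Depths are bounded, and we show by induction on $n$ that $\bbM_n$ is small. There are boundedly many classes of complements, and any of them can play the role of $Q$. So it suffices to treat the summands with vertex $Q$.

\smallskip\emph{Step 2: the test complexes.} Choose $(\bT_Q,\bB_Q)$ such that the Deligne-Lusztig variety of $(\bG^Q)^\circ$ attached to it has dimension $n$. There are boundedly many choices up to conjugacy. With Construction~\ref{Cons:Levi}, set
\[
Y=Y(\bU,\bL_0'),\qquad Z=\GGc(Y).
\]
The group $\Gamma$ acts on $Y$. The stabilizer of $g\bU$ in $\bG\rtimes Q$ is $g(\bU\rtimes Q)g\inv$, so the terms of $Z$ have transversal vertices.

Let $X$ be transversal and let $g\bU\in Y^X$. Since $p$ is not the characteristic of $\bG$, we may choose $g$ such that $X=gRg\inv$ with $R\le Q$. Then $(\bG/\bU)^X=g\bG^R/\bU^R$; cf.\ \cite[\S3]{BDR17}. As $F$ fixes $X$ pointwise, $g\inv F(g)$ lies in
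\[
(\bU\bL_0'F(\bU))^R=\bU^R(\bL_0')^RF(\bU^R).
\]
By Lang's theorem we may change $g$ within $g(\bG^R)^\circ$ so that $g\inv F(g)\in(\bL_0')^R$. Now ${}^g\bL_0$ is $F$-stable. Right translation by $g\inv$ identifies the part of $Y^X$ lying in $g(\bG^R)^\circ/\bU^R$ with the variety
\[
Y({}^g\bU^R,{}^g\bH)\quad\text{of the group }(\bG^X)^\circ,\qquad\text{where }\bH=\bL_0'\cap(\bG^R)^\circ.
\]
The fixed set $Y^X$ is a disjoint union of boundedly many such parts, permuted by $C_G(X)$. Recollection~\ref{Rec:algebraic} and Lemma~\ref{Lem:varieties} show that
\begin{equation}\label{eq:homotopy-bound}
|Z(X)|_{C_G(X)}\text{ is bounded for every transversal }X.
\end{equation}

If $X$ is a complement, then $\bH$ is a finite subgroup of $\bT_Q$. So $Y^X$ is a disjoint union of Deligne-Lusztig varieties of dimension $n$, and $Z(X)$ is a reduced complex of projectives. By Recollection~\ref{Rec:depth} and \eqref{eq:homotopy-bound}:
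\begin{enumerate}[(i)]
\item no summand of $\bbM_m$ with $m>n$ occurs in $Z$;
\item the summands of $\bbM_n$ occur only in degree $n$;
\item the summands of $\bbM_0,\dots,\bbM_{n}$ occur with bounded multiplicities.
\end{enumerate}
Moreover, each summand of $\bbM_n$ with vertex $Q$ occurs in one of our boundedly many complexes $Z$. It remains to show that the terms of $Z$ are small.

\smallskip\emph{Step 3: descent.} We bound $\|Z(X)\|_{C_G(X)}$ by descending induction on $|X|$. For complements this is \eqref{eq:homotopy-bound}. Let $X$ be smaller and let $i\neq n$. Consider the non-projective part of $Z^i(X)$ as a module for $N_\Gamma(X)/X$. It comes from the summands of $Z^i$ with vertices larger than $X$. These occur with bounded multiplicities, by the descending induction. By (i) and (ii) they are summands of the small module $\bbM_{-1}\oplus\dots\oplus\bbM_{n-1}$. So Lemma~\ref{Lem:all-but-one} applies to $Z(X)$, with $n$ as the exceptional degree, and it bounds $\|Z(X)\|_{C_G(X)}$.
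\end{proof}

%------------------------------------------------------------------------------
\section{Sources and Jordan decomposition}\label{sec:Jordan}

In this section $\bG$ has connected center and simply connected derived subgroup, and $Q$ acts algebraically. The rank is arbitrary. For a semisimple $p'$-element $s$ of the dual group $G^*$, let $e_s\in\kk G$ be the central idempotent of the corresponding union of Lusztig series. Each of its blocks contains a character of the series $\mathcal E(G,s)$ \cite[Theorem~9.12]{CE04}.

\begin{Rec}\label{Rec:BDR}
Let $\bL\bU$ be a parabolic subgroup such that $\bL$ is $F$-stable and both $\bL$ and $\bU$ are $Q$-stable. The group $\Lambda=(G\times L)\rtimes Q$ acts on $Y=Y(\bU,1)$. Let $e_t\in\kk L$ be $Q$-stable and set $C_t=\GGc(Y)e_t$. We use the following results of \cite[Theorem~B$'$]{BR03} and \cite[\S\S3, 4 and 7]{BDR17}, applied to the disconnected group $\bG\rtimes Q$.
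\begin{enumerate}[(1)]
\item For $Q$-stable $e_s$, the Brauer quotients of $e_sC_t$ are acyclic unless $t$ is conjugate to $s$.
\item Suppose $C_{\bG^*}(t)\subseteq\bL^*$. For every $p$-subgroup $P\le\Lambda$, the complex $C_t(P)$ has cohomology only in degree
\[
d(P)=\dim\big(\bU/(\bU\cap F\bU)\big)^P,
\]
where $P$ acts through $L\rtimes Q$. The cohomology $M$ of $C_t$ induces a Morita equivalence between $\kk Le_t$ and $\kk Ge_t$, under which corresponding blocks have a common defect group.
\end{enumerate}
\end{Rec}

\begin{Prop}\label{Prop:Jordan}
In the situation of Recollection~\ref{Rec:BDR}\,{\rm(2)}, let $S=M\otimes_{\kk L}S_L$ be a $Q$-stable simple module and let $X$ be a complement in $G\rtimes Q$. Every summand of $S|_X$ with vertex $X$ is a summand of $W\otimes S_L|_{X'}$, for a torsion module $W$ and a complement $X'$ in $L\rtimes Q$. Here $X$ and $X'$ are both identified with $Q$.
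\end{Prop}

\begin{proof}
Let $E=\GGc(\bU/(\bU\cap F\bU))$, a complex of $\kk\Lambda$-modules. The fixed sets are affine spaces, so the cohomology of $E(P)$ is $\kk$ in degree $2d(P)$. Bouc's criterion therefore applies to $C_t\otimes C_t^*$ and to $C_t\otimes C_t\otimes E^*$. It shows that $M\otimes M^*$ and $M\otimes M$ are $p$-permutation modules. So the restriction of $M$ to any $p$-subgroup is torsion.

Let $H$ be the preimage of $X$ in $\Lambda$, an extension of $X$ by $L$. Then $S|_X$ is the module of $L$-coinvariants of $M\otimes S_L$. As $M$ is projective over $L$, each indecomposable summand of $M|_H$ is a summand of some $\Ind_P^HW$, with $P\cap L=1$ and $W$ torsion. Its contribution to $S|_X$ is a summand of $\Ind_P^X(W\otimes S_L|_P)$. This has a summand with vertex $X$ only if $P$ maps onto $X$.
\end{proof}

To use this we need a $Q$-stable parabolic subgroup. Let $\Phi^\vee$ be the root system of $\bG^*$ and $\Phi_s^\vee$ that of $C_{\bG^*}(s)$. Let $e(s)$ be the $p'$-part of the exponent of the torsion subgroup of $\bbZ\Phi^\vee/\bbZ\Phi_s^\vee$. It equals $1$ if $C_{\bG^*}(s)$ is a Levi subgroup. That is always the case in type $A$, and in all classical types when $p=2$.

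\begin{Prop}\label{Prop:stable-Levi}
Let $S$ be a $Q$-stable simple $\kk Ge_s$-module such that $S|_Q$ has a summand with vertex $Q$. There are $\bL$, $\bU$ and $t$ as in Recollection~\ref{Rec:BDR}\,{\rm(2)}, with $t$ conjugate to $s$, such that $t^{e(s)}$ is central in $\bL^*$.
\end{Prop}

\begin{proof}
By Higman's criterion $\br_Q(e_s)\ne0$. By Recollection~\ref{Rec:depth} we can choose $(\bT_Q,\bB_Q)$ in Construction~\ref{Cons:Levi} such that $\br_Q(e_s)\RGc(Y(\bU,1)^Q)\ne0$. Recollection~\ref{Rec:BDR}\,(1) gives a $Q$-stable idempotent $e_t\in\kk L_0$, with $t$ conjugate to $s$ and $\br_Q(e_t)\ne0$.

Let $e'$ be the sum of the block idempotents of $L_0'$ covered by $e_t$. Then $\br_Q(e')$ is a nonzero idempotent in the group algebra of the $p$-group $(L_0')^Q$. So it is $1$, and $e'$ has augmentation $1$. Thus $e_t$ covers the principal block of $L_0'$. This means that $t$ is central in $\bL_0^*$, and corresponds to a $Q$-stable linear character of $L_0/L_0'$. We view $t$ as a $Q$-invariant character, of $p'$-order, of the cocharacter lattice of $\bL_0/\bL_0'$.

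Take roots with respect to a maximal torus of $\bL_0$, and let $\Phi_t$ be the set of roots $\alpha$ with $t(\alpha^\vee)=1$. It contains the roots of $\bL_0$. Let $\bA$ be the largest subtorus of $\bT_Q$ killed by $\Phi_t$, and let $\bL=C_\bG(\bA)$. This Levi subgroup is stable under $F$ and $Q$, and a generic cocharacter of $\bA$ provides a $Q$-stable parabolic subgroup. The group $C_{\bG^*}(t)$ is connected, so it lies in $\bL^*$.

Let $\alpha$ be a root of $\bL$. On $\bT_Q$ it is a rational combination of elements of $\Phi_t$. The torus $\bT_Q$ is the identity component of $Z(\bL_0)^Q$. Using an invariant scalar product, we see that the element $\sum_{u\in Q}u\alpha^\vee$, which is defined modulo the coroots of $\bL_0$, lies in $\bbZ\Phi^\vee\cap\bbQ\Phi_t^\vee$. The value of $t$ on it is $t(\alpha^\vee)^{|Q|}$. As $t$ has $p'$-order, we get $t(\alpha^\vee)^{e(s)}=1$.
\end{proof}

\begin{Cor}\label{Cor:bounded-rank}
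If the rank of $\bG$ is bounded, then the modules $S|_Q$, for $S$ simple and $Q$-stable, form a class of finite type.
\end{Cor}

\begin{proof}
By Propositions~\ref{Prop:stable-Levi} and~\ref{Prop:Jordan}, we may assume that $S$ belongs to $e_s$, where $s$ has bounded order modulo the center. Then $s^{p^m-1}$ is central for a bounded $m$, and defines a linear character $\mu$ of $G$.

Let $S$ be a constituent of $\chi\in\mathcal E(G,su)$, where $u$ is a $p$-element. Let $\sigma$ act on ordinary characters by raising $p'$-roots of unity to the power $p$ and fixing those of $p$-power order. The operation $\chi\mapsto\mu\inv\sigma^m\chi$ permutes $\mathcal E(G,su)$, which has at most $|W|^2$ elements. So a bounded power of it fixes $\chi$. By Proposition~\ref{Prop:DL}, a further bounded power fixes $S$. Hence $S|_{G'}$ is stable under a bounded power of $\sigma$, and so is $S|_Q$ by Remark~\ref{Rem:Clifford}\,(1). Apply Theorem~\ref{Thm:bounded-rank} and Proposition~\ref{Prop:criterion}.
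\end{proof}

%------------------------------------------------------------------------------
\section{The defect zero case}\label{sec:zero}

The number of projective factors in Lemma~\ref{Lem:tensor} is not bounded. For them, finite type is not enough, and we prove that they are torsion.

\begin{Thm}\label{Thm:torsion}
Let $Q$ act on a finite group $N$ and let $T$ be a $Q$-stable simple projective $\kk N$-module. Then $T|_Q$ is torsion.
\end{Thm}

\begin{proof}
The algebra $\End_\kk(T)$ is a block of $\kk N$, so $T|_Q$ is endo-permutation. We assume that it has a cap $W$ and show that $W$ has finite order. By Recollection~\ref{Rec:Dade}, this holds whenever
\begin{equation}\label{eq:dual}
T^*\simeq\sigma^iT\quad\text{for some }i.
\end{equation}

The $\kk[N\rtimes Q]$-module $T$ is induced from a primitive module for a subgroup $H$, with vertex meeting $N$ trivially. Apply Lemma~\ref{Lem:tensor} to a chief series through $H\cap N$. The factors are projective or one-dimensional. By Remarks~\ref{Rem:closure} and~\ref{Rem:Clifford}, we may thus assume that $N$ is solvable or quasi-simple. Simple modules for solvable groups are algebraic \cite{Ber79}, that is, their tensor powers form a class of finite type. This settles the first case.

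Let $N$ be quasi-simple. Its center has $p'$-order, so the kernel $Q_0$ of $Q\to\Out(N)$ acts through a homomorphism $Q_0\to N$. As $T$ is projective and $T|_{Q_0}$ has a cap, this homomorphism is trivial. So we may assume $Q\le\Out(N)$, and we are done if $Q$ is cyclic. This covers the covering groups of the sporadic groups, of the Tits group and of $A_n$ for $n\ne6$. It also covers the exceptional covers of groups of Lie type, including $A_6=\PSL_2(9)$: there, the stabilizer in $\Out(N)$ of an exceptional central character of $p'$-order has cyclic Sylow $p$-subgroups \cite[\S\S6.1, 6.3]{GLS98}. For the other groups of Lie type in characteristic $p$, the module $T$ is the Steinberg module and satisfies \eqref{eq:dual}.

In characteristic different from $p$, the group $\Out(N)$ has non-cyclic $p$-subgroups only in the following cases \cite[Theorem~2.5.12]{GLS98}. As usual, $\eps=-1$ denotes the twisted form.
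\begin{enumerate}[(a)]
\item Type $A^\eps$ with $p\mid q-\eps$, or a classical type with $p=2$.
\item Type $E_6$ or $E_7$ with $p=2$.
\item Type $D_4$ with $p=3$, or type $E_6^\eps$ with $p=3$ dividing $q-\eps$.
\end{enumerate}
View $T$ as a module for the simply connected group $K$, and choose $\bG$ and $S$ as in Recollection~\ref{Rec:Weil}. Let $S$ belong to $e_s$, in a block with defect group $D$. Then $D\cap K$ is central.

We claim that $C_{\bG^*}(s)$ is a Levi subgroup. This is clear in case (a). In the other cases $[D:Z(G)_p]\le p$, and $D=Z(G)_p$ in type $D_4$. The block meets $\mathcal E(G,s)$, so $C_{G^*}(s)$ has a unipotent character whose defect exceeds that of the center by at most $1$, and by $0$ in type $D_4$.

In case (b) the centralizers which are not Levi subgroups have type $A_2^3$ or $A_2A_5$, and a factor of type $A_2$ already contributes at least $2$ to the defect. In case (c) they have type $A_1^4$, $A_1^2A_3$ or $A_1A_5$, and a factor of type $A_1$ contributes at least $1$. In $E_6^\eps$, the central torus of the centralizer or its factor of type $A_5$ contributes at least $1$ more. The claim follows.

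By Propositions~\ref{Prop:stable-Levi} and~\ref{Prop:Jordan}, it suffices to show that $S_L|_{X'}$ is torsion, where now $t$ is central in $\bL^*$. Up to a linear character, the block of $S_L$ contains a unipotent character $\psi$. The restriction $\psi|_{L'}$ is irreducible and trivial on the center, and it lies in a block with central defect group. So $S_L|_{L'}$ is its reduction, a simple projective module for $L'/Z(L')$.

In the types at hand, unipotent characters are rational-valued, except for $E_6[\theta^{\pm1}]$, ${}^2E_6[\theta^{\pm1}]$, $E_7[\pm\xi]$ and the two characters $\phi_{512}$ of $E_7$ \cite{Gec03}. By their degrees, those of $E_7$ do not have central defect in case (b), and those of $E_6^\eps$ do not in case (c). This leaves those of $E_6^\eps$ with $p=2$. Their field of values is $\bbQ(\sqrt{-3})$, on which $\sigma$ acts as complex conjugation. So $S_L|_{L'}$ satisfies \eqref{eq:dual} in every case.
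\end{proof}

\begin{Cor}\label{Cor:delta-zero}
If $T$ is a simple projective $\kk N$-module, then $\delta_Q(T)$ is bounded.
\end{Cor}

\begin{proof}
By Clifford theory we may replace $Q$ by the stabilizer of $T$. Then $\Hom_N(T,-)$ is an equivalence from the $\kk[N\rtimes Q]$-modules lying over $T$ to $\kk Q$-modules. For $X$ transversal, it sends the relevant part of $\kk[(N\rtimes Q)/X]$ to $\Ind_X^Q(T^*|_X)$, which is torsion. So $\delta_Q(T)$ is at most the sum of the dimensions of the indecomposable torsion modules.
\end{proof}

%------------------------------------------------------------------------------
\section{Classical groups}\label{sec:classical}

\begin{Hyp}\label{Hyp:classical}
In this section $p$ is odd, and $K$ is a simply connected group of classical type and rank greater than $4$ over $\bbF_q$, with $p\nmid q$. In type $A^\eps$ we assume $p\nmid q-\eps$. We are given an action of $Q$ on $K$ and a $Q$-stable simple $\kk K$-module $T$.
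\end{Hyp}

\begin{Rem}\label{Rem:field}
The center of $K$ and its groups of diagonal and graph automorphisms have $p'$-order. So after changing the complement in $K\rtimes Q$, we may assume that $Q$ acts through a group $\langle F_0\rangle$ of field automorphisms, where $F=F_0^m$ and $m$ is odd. The original group becomes another complement $X$. Choose a regular embedding $\bG$ compatible with $F_0$, and a $Q$-stable simple $\kk G$-module $S$ above $T$, belonging to $e_s$.

The class of $s$ is $F_0$-stable and $C_{\bG^*}(s)$ is connected, so we may take $s$ fixed by $F_0$. As $F_0$ acts with $2$-power order on the root datum of $C_{\bG^*}(s)$, every split Levi subgroup $\bM$ of $C_{\bG^*}(s)$ has an $F_0$-stable conjugate. The centralizer in $\bG^*$ of its split central torus is then an $F_0$-stable split Levi subgroup $\bL^*$, with $C_{\bL^*}(s)=\bM$. We say that the dual Levi subgroup $\bL\le\bG$ is \emph{attached} to $\bM$.
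\end{Rem}

Suppose that $s$ is isolated, meaning that its centralizer lies in no proper Levi subgroup. Then $s^2$ is central. Up to isogeny and central tori, $H=C_{G^*}(s)$ is $\GL_n(q)$, or $\GU_n(q)$, or a product of at most two groups of types $B$, $C$, $D$ over $\bbF_q$, or one such group over $\bbF_{q^2}$. We call these the \emph{factors} of $H$. When discussing a factor, $q$ denotes the order of its own field.

\begin{Rec}\label{Rec:abacus}
Unipotent characters of a factor are labelled by configurations of beads. The positions form the set $\bbN$ in type $A$, and $\bbN\times\{0,1\}$ otherwise (Lusztig's symbols). There are two ways to move a bead:
\[
\begin{array}{l|l|l|l}
 & e & \text{step }a & \text{hook }c\\ \hline
\GL & \text{order of }q\bmod p & x\mapsto x+1 & x\mapsto x+e\\
\GU & \text{order of }-q\bmod p & x\mapsto x+2 & x\mapsto x+e\\
B,C,D & \text{order of }q\bmod p,\text{ odd} & (x,\iota)\mapsto(x+1,\iota) & (x,\iota)\mapsto(x+e,\iota)\\
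B,C,D & \text{order of }q\bmod p,\text{ even} & (x,\iota)\mapsto(x+1,\iota) & (x,\iota)\mapsto(x+\frac e2,1-\iota)
\end{array}
\]
Exchanging the rows of a symbol $\lambda$ gives a symbol $\lambda^\sharp$, which labels the same character. If $\lambda=\lambda^\sharp$, the symbol is \emph{degenerate} and stands for a sum of two characters, exchanged by the graph automorphism. Undoing as many hooks as possible yields the \emph{core} of $\lambda$. The number of hooks undone is its \emph{weight}.

Consider Harish-Chandra restriction to a maximal split Levi subgroup with general linear factor of degree $n$. Its component at the Steinberg character of that factor is obtained by moving $n$ distinct beads back one step each, in all possible ways. See \cite[Chapter~4]{GM20}.

The prime $p$ is \emph{unitary} for $\GU$ with $e$ odd and for types $B$, $C$, $D$ with $e$ even. Otherwise it is \emph{linear}. All factors of $H$ fall into the same case.
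\end{Rec}

\begin{Rec}\label{Rec:blocks}
Jordan decomposition labels $\Irr(G)$ by classes of pairs $(x,\lambda)$, with $x\in G^*$ semisimple and $\lambda$ a unipotent character of $C_{G^*}(x)$. For our groups it is determined by the multiplicities in Deligne-Lusztig characters, and it commutes with Harish-Chandra induction \cite[Chapter~4]{GM20}.

By \cite{FS82,FS89,CE99,Eng08}, a block $b$ of $e_s$ is given by a core $\kappa$ and a weight $w$ for each factor of $H$, as follows. The centralizer of a $p$-element $u$ in a factor is a product of linear or unitary groups and of a \emph{fixed part}. The fixed part is a group of the same family as the factor, acting on the fixed space of $u$. The character $(su,\lambda)$ lies in $b$ if and only if, in each factor, the label of $\lambda$ on the fixed part has core $\kappa$. The two characters of a degenerate core are distinguished only when $w=0$.

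The defect groups of $b$ have rank at least $w$. There is an element $u_0$ whose centralizer in each factor is the product of the group of $\kappa$ with $\GL_w$ (linear $p$) or $\GU_w$ (unitary $p$) over an extension field. The character $(su_0,1\boxtimes\kappa)$ has height zero in $b$. Field automorphisms fix the unipotent labels, so all blocks constructed below are $Q$-stable.
\end{Rec}

In the next two propositions, $b$ is such a block, with bounded weights, and $Q$ acts by field automorphisms.

\begin{Prop}\label{Prop:linear}
If $p$ is linear, then $\delta_Q(\chi)$ is bounded for $\chi\in\Irr(b)$.
\end{Prop}

\begin{proof}
In each factor of $H$, take the split Levi subgroup which is the product of the group of $\kappa$ with $\GL_{ew}(q)$, or with $\GL_{ew/2}(q^2)$ in the case of $\GU$. Let $\bL$ be attached to the resulting $\bM$, and let $U$ be the unipotent radical of a $Q$-stable parabolic subgroup of $G$ with Levi complement $L$. Let $c$ be the block of $L$ given by $s$, the principal blocks of the general linear factors, and the cores $\kappa$. Set $f=b\,e_Uc$, where $e_U$ is the averaging idempotent of $U$.

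We may choose $u_0$ with $C_{\bG^*}(su_0)\subseteq\bM$. The character $\psi=(su_0,1\boxtimes\kappa)$ of $L$ then induces irreducibly to the character of $G$ with the same label. So Proposition~\ref{Prop:transfer} gives $\delta_Q(\chi)\le\delta_Q(f\chi)$.

The character $f\chi$ has boundedly many constituents. Indeed, if $\chi=(su,\lambda)$, the $p$-part of the label of a constituent is a conjugate of $u$ supported on the general linear factors. These have bounded degree, so there are boundedly many choices. For each choice, the multiplicities count ways of undoing boundedly many steps to reach the prescribed core $\kappa$.

Finally, $L'$ is a product of at most two groups of bounded rank and of one classical group $K_0$. A character of $c$ has boundedly many constituents on $L'$; in type $A$, note that its component on $K_0$ is unipotent. Their components on $K_0$ have defect zero. So $\delta_Q$ is bounded on $\Irr(c)$, by Lemma~\ref{Lem:delta}, Theorem~\ref{Thm:bounded-rank} and Corollary~\ref{Cor:delta-zero}.
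\end{proof}

For unitary primes we shrink the core instead. In type $A$, read $\kappa^\sharp$ as $\kappa$, and regard no core as degenerate.

\begin{Lem}\label{Lem:Scopes}
Let $p$ be unitary and let $\kappa$ be a core whose rank is large in terms of $w$. There are an integer $n>0$ and a core $\kappa'$ of smaller rank with the following property. Let $\lambda$ have core $\kappa$ and weight at most $w$. Among the configurations obtained from $\lambda$ by moving at most $n$ beads back one step each, exactly one has weight at most $w$ and core $\kappa'$ or $\kappa'^\sharp$. It is obtained by moving exactly $n$ beads, and it has the same weight as $\lambda$.

If $\kappa$ is degenerate then so is $\kappa'$. The rank of $\kappa'$ tends to infinity with that of $\kappa$.
\end{Lem}

\begin{proof}
The orbits of $c$ are $e\ge2$ runners, indexed by $\bbZ/e$ so that $a$ maps runner $j$ to runner $j+1$. We have $a^e=c^2$. Let $y_j$ be the top bead of $\kappa$ on runner $j$, and define $k_j$ by $y_{j+1}=c^{k_j}a\,y_j$. Then $\sum k_j=-2$. The $k_j$ determine $\kappa$ up to equivalence. So when the rank is large, some $k=k_i$ exceeds $5w+3$.

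If $\kappa$ is not degenerate, let $\kappa'$ be obtained by moving the top $k$ beads of runner $i+1$ back to runner $i$, and let $n=k$. For symbols write $e=2d$, so that $\sharp$ exchanges runners $j$ and $j+d$. If $\kappa$ is degenerate, then $k_{i+d}=k$ and hence $d\ge2$. In that case make the same move at both $i$ and $i+d$, and let $n=2k$. The last two assertions are now clear.

Since $\lambda$ has weight at most $w<k$, no bead on its runner $i$ can move forward. So exactly $k$ beads on runner $i+1$ can move back. Moving them all, and likewise at $i+d$ in the degenerate case, gives a configuration with core $\kappa'$ and the same weight.

Conversely, let $\mu$ be a configuration as in the statement. Let $\beta_j$ be the number of beads moved from runner $j+1$ to runner $j$ in passing from $\lambda$ to $\mu$, and let $\gamma_j$ be the corresponding number for $\kappa$ and $\kappa'$. So $\sum\beta_j\le\sum\gamma_j$. A core is determined by the numbers of beads on the runners. If $\mu$ has core $\kappa'$, then $\beta-\gamma$ is constant. Some $\gamma_j$ vanishes, so $\beta=\gamma$, and $\mu$ is the configuration found above.

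It remains to exclude the core $\kappa'^\sharp$, for symbols with $\kappa$ and $\kappa'$ non-degenerate. Counting the beads on runners $j$ and $j+d$ together shows that $\beta_j+\beta_{j+d}-\gamma_j-\gamma_{j+d}$ is constant.

Suppose $d\ge2$. The constant is zero as before, so $\beta$ is supported on $\{i,i+d\}$ and $\beta_i+\beta_{i+d}=k$. Runners $i$ and $i+1$ of $\mu$ carry weight at least $\beta_i(k-\beta_i)$, which forces $\beta_i\in\{0,k\}$. But $\beta_i=0$ gives $\kappa=\kappa^\sharp$, and $\beta_i=k$ gives $\kappa'=\kappa'^\sharp$.

Suppose $d=1$. Runner $i+1$ has $k+1$ more beads than runner $i$ in $\kappa$, and $k-1$ more in $\kappa'^\sharp$. So $\beta_i=\beta_{i+1}+1$. A bead can move back only if there is a gap below it in its row. No bead on runner $i$ of $\kappa$ has such a gap, so at most $2w+1$ beads on runner $i$ of $\lambda$ do. Hence $\beta_i+\beta_{i+1}\le4w+3$. Comparing ranks gives $\beta_i+\beta_{i+1}\ge k-w$, a contradiction.
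\end{proof}

\begin{Prop}\label{Prop:unitary}
If $p$ is unitary, then $\delta_Q(\chi)$ is bounded for $\chi\in\Irr(b)$.
\end{Prop}

\begin{proof}
Suppose that some factor has a core $\kappa$ of large rank, and take $n$ and $\kappa'$ from Lemma~\ref{Lem:Scopes}. Let $\bM$ be the split Levi subgroup obtained by splitting off a general linear group of degree $n$ from that factor, and let $\bL$ be attached to it. Then $\bL'=\bK_1\times\bK_2$, where $\bK_1$ accounts for the general linear group and $\bK_2$ is in the same family as $\bG'$. Set $\bG_i=Z(\bL)\bK_i$. These groups have connected center, and $L$ is the central product of $G_1$ and $G_2$.

The image of $s$ in $G_2^*$ is isolated. Let $c$ be the block of $G_2$ with this label and with the same weights and cores as $b$, except that $\kappa'$ replaces $\kappa$. Let $U$ be as in the previous proof. Let $e_\xi$ be the idempotent of a $Q$-stable regular character of a maximal unipotent subgroup of $G_1$. Set
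\[
f=b\,e_U\,e_\xi\,e_s^L\,c,
\]
where $e_s^L\in\OO L$ is the idempotent of the series of $s$. This is an idempotent fixed by $G_2\rtimes Q$. The idempotent $e_\xi$ has rank one on the characters of $G_1$ whose unipotent label is the Steinberg character, and it kills the others.

Let $\chi=(su,\lambda)\in\Irr(b)$. A constituent of $f\chi$ comes from a conjugate $u'\in M$ of $u$. Its label on the fixed part is obtained from that of $\chi$ by moving $n'$ beads back one step each, where $n'\le n$ is the dimension of the fixed space of $u'$ in the general linear factor. By Lemma~\ref{Lem:Scopes}, $n'=n$ and the new label is unique. So $u'$ is trivial on the general linear factor. As $\kappa'$ has positive rank, this determines $u'$ up to conjugacy in $M$. The other components of $\lambda$ are unchanged.

Hence $f\chi$ is irreducible, with one exception: if $\kappa'$ is degenerate and $\kappa$ is not, then $f\chi$ may have two constituents. (When both are degenerate, the two characters of a degenerate symbol restrict to the two characters of the new one. If $w=0$, we choose $c$ accordingly.)

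The same computation shows that $\psi=(su_0,1\boxtimes\kappa')$ is sent by $\OO Gf\otimes_{\OO G_2}-$ to the character $(su_0,1\boxtimes\kappa)$. The torus $Z(\bL)/Z(\bG)$ has $p'$-order because $p$ is unitary, so these two characters have the same defect. Proposition~\ref{Prop:transfer} gives $\delta_Q(\chi)\le\delta_Q(f\chi)$.

Now replace $(G,b)$ by $(G_2,c)$ and repeat. A degenerate core stays degenerate, so the exception occurs at most once for each factor of $H$. We thus lose a factor of at most $4$ in total. The process ends with a group $G$ whose derived subgroup has bounded rank, and the $p$-rank of $G/G'$ is still bounded. Conclude by Lemma~\ref{Lem:delta}\,(a) and Theorem~\ref{Thm:bounded-rank}.
\end{proof}

\begin{Cor}\label{Cor:classical}
Under Hypotheses~\ref{Hyp:classical}, suppose that $s$ is isolated and that the block of $T$ has defect groups of bounded sectional rank. Then the modules $T|_Q$ form a class of finite type.
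\end{Cor}

\begin{proof}
We use the notation of Remark~\ref{Rem:field}, so the module in question is a summand of $S|_X$. The weights of the block $b$ of $S$ are bounded. So $\delta_X(S)=\delta_Q(S)$ is bounded, by Propositions~\ref{Prop:linear} and~\ref{Prop:unitary}.

The twist $\sigma$ sends $(su,\lambda)$ to $(s^pu,\lambda)$, and $s^{p-1}$ is central. So $\sigma$ acts on $\Irr(b)$, and hence on the Brauer characters of $b$, as multiplication by one linear character. By Remark~\ref{Rem:Clifford}\,(1), $S|_X$ is $\sigma$-stable. Apply Proposition~\ref{Prop:criterion}.
\end{proof}

%------------------------------------------------------------------------------
\section{Feit's conjecture}\label{sec:Feit}

\begin{Thm}[The quasi-simple case]\label{Thm:quasi-simple}
Let $K$ run through the quasi-simple groups with center of $p'$-order and with an action of $Q$. Let $T$ run through the $Q$-stable simple $\kk K$-modules in blocks whose defect groups have bounded sectional rank. Then the modules $T|_Q$ form a class of finite type.
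\end{Thm}

\begin{proof}
We may discard finitely many groups, hence the sporadic groups and the exceptional covers. By Theorem~\ref{Thm:torsion} we may assume that $T$ is not projective. For groups of Lie type in characteristic $p$, the defect groups are then Sylow subgroups \cite[Chapter~6]{CE04}, which leaves finitely many groups.

For alternating groups and their double covers, bounded rank means bounded weight, hence bounded defect. The module $T|_Q$ is the restriction of a simple module of $K$ or, for $p=2$, possibly of the symmetric group. For these families there are finitely many source algebras with a given defect group $D$ \cite{Pui94,Kes96,Kes02}; see also \cite{DM12}. So the restrictions to $D$ of the simple modules of these source algebras form a finite set. Each of our simple modules is a summand of a module induced from one of them, and the Mackey formula gives finite type.

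Let $K$ be of Lie type in characteristic different from $p$, and replace it by the simply connected group. The case of bounded rank follows from Recollection~\ref{Rec:Weil} and Corollary~\ref{Cor:bounded-rank}. So let $K$ be classical of large rank, and choose $\bG$, $S$ and $s$ as before. The defect groups of the block of $S$ still have bounded sectional rank. We look for $\bL$, $\bU$ and $t$ as in Recollection~\ref{Rec:BDR}\,(2), with $t$ isolated in $\bL^*$.

If $p=2$, or if $K$ has type $A^\eps$ with $p\mid q-\eps$, Proposition~\ref{Prop:stable-Levi} provides them. Otherwise we are under Hypotheses~\ref{Hyp:classical}. Take $t=s$ fixed by $F_0$ as in Remark~\ref{Rem:field}, and let $\bL^*$ be the smallest Levi subgroup containing its centralizer. It is $F_0$-stable. After restriction of scalars, $Q$ permutes the factors of $\bG^m$, so it stabilizes $\bL^m$ and $\bU^m$ for any choice of $\bU$.

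By Proposition~\ref{Prop:Jordan} it suffices to treat the modules $S_L|_{X'}$. The group $L'$ is a direct product of simply connected classical groups $K_i$. By Remark~\ref{Rem:Clifford}, $S_L|_{X'}$ is a sum of modules induced from tensor products of tensor-induced modules $T_i|_R$. Here $T_i$ is a simple $\kk K_i$-module and $R\le X'$. In each product, all but boundedly many $T_i$ are projective, because the defect groups have bounded sectional rank. The projective ones contribute a torsion module, by Theorem~\ref{Thm:torsion}.

Consider one of the other $T_i$. Its semisimple label is isolated. If $p=2$, or if $K_i$ has type $A^\eps$ over a field of order $q_i$ with $p\mid q_i-\eps$, then the label is trivial. In these cases the principal block is the only unipotent block (\cite{FS82} and \cite[Theorem~21.14]{CE04}). So a Sylow $p$-subgroup of $K_i$ has bounded sectional rank, and $K_i$ has bounded Lie rank, a case already treated. In all other cases, either the rank is at most $4$ or Corollary~\ref{Cor:classical} applies. We conclude by Remark~\ref{Rem:closure}.
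\end{proof}

\begin{Thm}[Feit's conjecture]\label{Thm:Feit}
Only finitely many isomorphism classes of $\kk Q$-modules are sources of simple modules with vertex $Q$.
\end{Thm}

\begin{proof}
Let $S$ be a simple $\kk G$-module with vertex $Q$ and source $V$. We may assume that $S$ is primitive. The source $V$ is a summand of $S|_Q\simeq\bigotimes_iT_i|_Q$, with the $T_i$ as in Lemma~\ref{Lem:tensor}.

If the $i$-th chief factor is a $p$-group, then $T_i|_Q$ is trivial. If it is an abelian $p'$-group, then $T_i|_Q$ is torsion by Theorem~\ref{Thm:torsion}. If it is non-abelian, then $T_i$ is an outer tensor product of simple modules $T_{ij}$ for quasi-simple groups, and we decompose $T_i|_Q$ by Remark~\ref{Rem:Clifford}\,(2).

By Lemma~\ref{Lem:tensor}\,(b), the product of the orders of the vertices of all the $T_{ij}$ is at most $|Q|$. So at most $\log_p|Q|$ of them are not projective. By Lemma~\ref{Lem:rank} and Theorem~\ref{Thm:quasi-simple}, these contribute factors from a class of finite type. The projective ones contribute torsion modules. Hence $S|_Q$ is the tensor product of one torsion module and boundedly many modules from a class of finite type. So the modules $S|_Q$ form a class of finite type.
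\end{proof}

%------------------------------------------------------------------------------
\section{Examples with small vertex and large defect}\label{sec:example}

We finish with the answer to Puig's question. Let $p$ be odd, and let the $p$-part of $q-1$ be $p^a>1$. Let $A$ be the Sylow $p$-subgroup of the diagonal torus of $\PGL_p(q)$. A Sylow $p$-subgroup of $\PGL_p(q)$ is $P=A\rtimes C_p$, where $C_p$ permutes the coordinates cyclically.

Every $x\in P\smallsetminus A$ has order $p$. Its centralizer in $A$ is generated by $z=\mathrm{diag}(1,\zeta,\dots,\zeta^{p-1})$, where $\zeta$ has order $p$. So
\[
E_x:=C_P(x)=\langle z,x\rangle\simeq C_p\times C_p .
\]

\begin{Lem}\label{Lem:free}
Every $\kk P$-module $M$ which is free over $A$ is a summand of a sum of modules induced from the subgroups $E_x$.
\end{Lem}

\begin{proof}
Let $\beta\in H^2(P,\bbF_p)$ be the class of $0\to\kk\to\kk[P/A]\to\kk[P/A]\to\kk\to0$. After tensoring with $M$, the middle terms become projective. So $\beta$ acts invertibly on $\widehat{\Ext}{}^*_P(M,M)$. The transfers from the $E_x$ span an ideal of this ring. By Higman's criterion, it suffices to show that some power of $\beta$ is a sum of transfers from the $E_x$.

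Let $E=E_x$. The polynomial part of $H^*(E,\bbF_p)$ is generated by $\beta$ and a second class $\gamma$ of degree two. The group $N_P(E)/E$ has order $p$, and its elements act by $\gamma\mapsto\gamma+j\beta$ for $j\in\bbF_p$. The sum of the conjugates of $y_E=-\beta\gamma^{p-1}$ is therefore $\beta^p$. Letting $E$ run through the conjugacy classes of subgroups $E_x$, set
\[
\eta=\beta^p-\sum_E\tr_E^P(y_E).
\]
Transfers from proper subgroups of an elementary abelian group vanish. So by the Mackey formula $\eta$ restricts to zero on each $E_x$. It also restricts to zero on the elementary abelian subgroups of $A$, since $\beta$ does. Every elementary abelian subgroup of $P$ lies in $A$ or in some $E_x$. By Quillen's theorem \cite{Qui71}, $\eta$ is nilpotent, and the claim follows.
\end{proof}

\begin{Thm}\label{Thm:example}
The principal $p$-block of $\PSL_p(q)$ has defect groups of order $p^{a(p-1)}$, and it contains a simple module with vertex $C_p\times C_p$.
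\end{Thm}

\begin{proof}
The order formula gives the first claim. Let $\theta$ be a character of $\bbF_{q^p}^\times$ of order $p^{a+1}$. Then $\theta^q\ne\theta$, so $\theta$ defines a cuspidal irreducible character $\chi$ of $\GL_p(q)$, of degree $\prod_{i<p}(q^i-1)$ \cite{Gre55}. Since $\theta$ has $p$-power order and $p\mid q-1$, the character $\chi$ lies in the principal block \cite{FS82}.

Let $H\le\GL_p(q)$ be the subgroup of matrices with last row $(0,\dots,0,1)$. The restriction $\chi|_H$ is irreducible \cite{Gel70}, and it has defect zero because $|H|/\chi(1)$ is a power of $q$. So the reduction $M$ of $\chi$ is simple, and it is projective over $H$. The center acts trivially on $M$, as $\theta$ has $p$-power order. Thus $M$ lies in the principal block of $\PGL_p(q)$. The image of $H$ contains $A$, so $M$ is free over $A$. By Lemma~\ref{Lem:free}, some $E_x$ contains a vertex of $M$.

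Let $S$ be a simple summand of the restriction of $M$ to $\PSL_p(q)$. It lies in the principal block, and its vertex $Q$ embeds in $C_p\times C_p$. By Kn\"orr's theorem, $C_D(Q)\le Q$ for some Sylow subgroup $D\ge Q$. As $|D|\ge p^2$, this forces $|Q|\ge p^2$.
\end{proof}

\begin{Rem}
By Dirichlet's theorem, every $a\ge1$ occurs. Taking direct products with a $p$-group $R$ gives simple modules with vertex $R\times C_p\times C_p$ in blocks of arbitrarily large defect. By Theorem~\ref{Thm:Feit}, their sources nevertheless run through a finite set.
\end{Rem}

%------------------------------------------------------------------------------
\end{document}
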